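# Marked area spectrum rigidity for $k$-surfaces

Claude

*Autonomous unpublished manuscript*

# Rigidité du spectre marqué des aires des $k$-surfaces

**Abstract:** We prove that a negatively curved metric on a closed 3-manifold is determined up to isometry by the areas of its closed quasi-Fuchsian $k$-surfaces, marked by their surface subgroups. Alvarez–Lowe–Smith proved this when one metric is hyperbolic and the other has curvature at most $-1$. We also show that these areas generate a discrete subgroup of $\mathbb R$ only in constant curvature, and that the marked energy spectrum separates metrics of non-constant curvature. The proof extracts from the areas the data of a Calderón problem at infinity for the Jacobi operator, and then solves this problem.

**Résumé :** Nous montrons qu'une métrique à courbure négative sur une 3-variété fermée est déterminée, à isométrie près, par les aires marquées de ses $k$-surfaces quasi-fuchsiennes. Ces aires n'engendrent un sous-groupe discret de $\mathbb R$ qu'en courbure constante, et le spectre marqué des énergies sépare les métriques de courbure non constante. La preuve repose sur un problème de Calderón à l'infini pour l'opérateur de Jacobi.

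## 1 - Introduction.

**1.1 - Marked area spectra.** Labourie showed in [21] that, in a closed negatively curved 3-manifold, surfaces of constant extrinsic curvature $k$, or *$k$-surfaces*, behave in many ways like geodesics. For geodesics, the central inverse problem is the Burns–Katok conjecture [9] that the marked lengths of closed geodesics determine the metric. We prove the corresponding statement for areas of closed $k$-surfaces.

Let $X/\Pi$ be a closed, oriented 3-manifold with universal cover $X$, and let $h$ be a smooth metric on it of sectional curvature less than $-k$, where $k>0$. By hyperbolization, $\Pi$ is a lattice in $\mathrm{PSL}(2,\mathbb C)$ and $\partial_\infty X=\hat{\mathbb C}$. A *quasi-Fuchsian curve* is the limit set of a quasi-Fuchsian closed surface subgroup of $\Pi$, and a *quasi-Fuchsian domain* is either side of such a curve. Each such domain $\Omega$ is faced by a unique $k$-disk $D_\Omega\subseteq X$. The *marked area spectrum* is the function
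$$\mathrm{MAS}_{k,h}(\Omega):=\mathrm{Area}_h\big(D_\Omega/\mathrm{Stab}_\Pi(\Omega)\big).\tag{1.1}$$

**Theorem 1.1.1**

*Let $h$ and $h'$ be metrics on $X/\Pi$ of sectional curvature less than $-k$. If $\mathrm{MAS}_{k,h}=\mathrm{MAS}_{k,h'}$, then there is an isometry from $h$ to $h'$ homotopic to the identity.*

Constant curvature can be detected even without the marking.

**Theorem 1.1.2**

*The values of $\mathrm{MAS}_{k,h}$ generate a discrete subgroup of $\mathbb R$ if and only if $h$ has constant curvature.*

Replacing area in (1.1) by the integral of mean curvature gives the *marked energy spectrum*.

**Theorem 1.1.3**

*Two metrics on $X/\Pi$ of non-constant sectional curvature less than $-k$ with the same marked energy spectrum are isometric.*

The closest earlier result is Theorem 5.1.5 of Alvarez–Lowe–Smith [4], which builds on the work [10] of Calegari–Marques–Neves. It is the case of Theorem 1.1.1 where $h'$ is hyperbolic and $h$ has curvature at most $-1$. In [5], the same authors compare energy spectra with the hyperbolic one under the opposite curvature bound, and pose energy rigidity as a problem which is open even infinitesimally. As noted in [3], the previous results for marked area spectra all compare a metric with the hyperbolic one under a one-sided bound. Theorem 1.1.1 needs no comparison, pinching or closeness hypothesis. For energy, we leave open the case where exactly one metric has constant curvature. For related problems concerning minimal surfaces in manifolds with boundary, see [2], [3] and [11].

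**1.2 - Interactions.** We modify a closed surface in two distant places and study the mixed difference of the resulting areas. The two modifications interact through the Jacobi operator. In variable curvature this operator is not symmetric, and along suitable axes one direction of propagation dominates. The interaction then factors as the *displacement* caused by one modification times the *response* of the area of the other. We show that the response cannot vanish identically, and deduce that the spectrum determines displacements at infinity. These determine the conformal structure of every $k$-disk, and finally the metric.

Mixed differences play here the role of Otal's cross ratio [23]. The idea of passing from areas to a Calderón problem for the Jacobi operator is due to Alexakis–Balehowsky–Nachman [2]. Our problem is posed at infinity, where the coefficients have no limit. We solve it by adapting the cross theorems of complex analysis (see [18], and [12] for a related continuation argument in inverse problems), using quantitative Runge approximation in the spirit of [26].

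**1.3 - Structure of the paper.**

**A -** Section 2 collects estimates for $k$-disks and their Jacobi operators.

**B -** Section 3 solves two linear inverse problems on the hyperbolic plane.

**C -** Section 4 gives a criterion for a function of a marked $k$-disk to depend only on its normal vector.

**D -** Section 5 computes the interaction, and Section 6 shows that it does not vanish.

**E -** Section 7 proves the three theorems.

## 2 - $k$-disks and their Jacobi operators.

**2.1 - Disks over simply connected domains.** A *domain* is a connected, simply connected, open subset of $\hat{\mathbb C}$ omitting at least two points. Let $\mathrm{PD}$ be the space of pointed domains with the Carathéodory topology. By Koebe's theorem, $\mathrm{PD}/\Pi$ is compact.

**Lemma 2.1.1**

*For every domain $\Omega$, there is a unique complete convex $k$-surface $D_\Omega$ whose outward normal rays define a homeomorphism onto $\Omega$. It varies continuously over $\mathrm{PD}$ in the $C^\infty_{\rm loc}$ sense, and moves outwards when $\Omega$ shrinks.*

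**Proof:** For Jordan domains, existence and monotonicity are Theorem 2.4.1 and Lemma 2.4.3 of [4]. Consider a sequence of disks whose domains have complements converging to a continuum $E$ which is not a point. Using disks over small round domains as barriers, we see that any limit of the convex sets that they bound has ideal boundary $E$. This limit is thus not a geodesic, and the convergence is smooth by Lemma 2.2.4 of [4]. Each component of the limit surface solves the asymptotic Plateau problem for a component of $\hat{\mathbb C}\setminus E$, and this problem has at most one solution [21]. It suffices to apply this first to exhaustions by Jordan domains, and then to arbitrary sequences. $\square$

We identify $D_\Omega$ with $\Omega$, and furnish it with the hyperbolic metric conformal to its second fundamental form $\mathrm{II}$. By compactness, this metric is uniformly equivalent to the induced metric, with bounds on all derivatives. It is also uniformly quasi-isometric to the Poincaré metric of $\Omega$, so its ideal boundary is the circle of prime ends.

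Let $\nu$ be the outward normal and $A$ the shape operator. Denote $H:=\mathrm{Tr}(A)$, $\hat A:=\mathrm{Adj}(A)$ and $W:=-R(\cdot,\nu)\nu$, so that $W>k$. The normal graph of $f$ has extrinsic curvature $k-Lf+O(|f|_{C^2}^2)$, where
$$Lf:=\langle\hat A,\mathrm{Hess}f\rangle-\langle\hat A,W-k\rangle f.\tag{2.1}$$
By Codazzi's equation, $\mathrm{div}\hat A=-\mathrm{Ric}(\nu)^\top$, and so
$$\langle\hat A,\mathrm{Hess}f\rangle=\mathrm{div}(\hat A\nabla f)+\beta(\hat A\nabla f),\qquad\beta:=k^{-1}\mathrm{Ric}(\nu,A\,\cdot).\tag{2.2}$$
Passing to the adjoint $L^*$ changes the sign of $\beta$, and conjugating by a positive function changes $\beta$ by an exact form.

**2.2 - Potential theory.** We call an operator $L=a^{ij}\nabla_i\nabla_j+b^i\nabla_i-c$ on $\mathbb H^2$ *admissible* if its coefficients and all their derivatives are bounded, and $a$ and $c$ are uniformly positive. We call it *conformal* if, in addition, $a$ is a multiple of the metric. The operators (2.1) are uniformly admissible and conformal. Bounded solutions obey the maximum principle on every open set, with no condition at infinity.

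Let $G$ be the Green function, with $L_xG(x,y)=-\delta_y$. In pointwise estimates, $G$ stands for $\min(G,1)$. The letters $C$ and $\alpha$ denote positive constants which may change from line to line. Given a geodesic $(x_t)$, let $U_t$ be the half-plane bounded by the perpendicular at $x_t$ and containing $x_{t+1}$. We call $x_t$ its *base*. We use the following results of Ancona [6].

(A1) $G(x,y)\leqslant Ce^{-\alpha d(x,y)}$ and $\int G(x,y)\,dy\leqslant C$.

(A2) $G(x,z)\asymp G(x,y)G(y,z)$ whenever $y$ is at bounded distance from $[x,z]$.

(A3) If $f_1,f_2$ are bounded positive solutions on $U_0$, then $\log(f_1/f_2)$ has oscillation at most $Ce^{-\alpha t}$ on $U_t$, for $t\geqslant1$.

(A4) The Martin kernels $P_\zeta:=\lim_{y\to\zeta}G(\cdot,y)/G(o,y)$, for $\zeta\in\partial\mathbb H^2$, exist and are minimal.

Here (A3) is the iterated boundary Harnack inequality, which applies because constants are potentials. Conjugating $L^*$ by a positive solution of $L^*\varphi=-\varepsilon\varphi$ makes it admissible. Starred symbols refer to $L^*$, so that $G^*(x,y)=G(y,x)$.

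**Lemma & Definition 2.2.1**

*Let $v$ be bounded on $U_0$, and suppose that $|v|\leqslant s_0$ and that $|Lv|\leqslant s_j$ on $U_j$ for every integer $j\geqslant0$. Then*
$$\sup_{U_t}|v|\leqslant C\sum_{0\leqslant j\leqslant t}G(x_t,x_j)s_j.\tag{2.3}$$
*If $s_j/G(x_j,x_0)$ decays exponentially, then $v/G(\cdot,x_0)$ converges at a uniform exponential rate at bounded distance from the ray. We call the limit the boundary value $\mathrm b_\zeta v$, where $\zeta$ is the end of the ray.*

**Proof:** Let $\chi$ be a cut-off supported in $U_{1/2}$ and equal to $1$ on $U_1$. Then $\chi v=-\int G(\cdot,z)L(\chi v)(z)\,dz$. If $z\in U_j\setminus U_{j+1}$, $x\in U_t$ and $t\geqslant j+2$, then $G(x,z)\leqslant CG(x_t,x_j)G(x_j,z)$ by (A2). Together with (A1), this gives (2.3). By (A3), $\log(G(\cdot,z)/G(\cdot,x_0))$ has oscillation $O(e^{-\alpha(t-j)})$ on $U_t$, which gives the convergence. $\square$

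Let $L_s$ be a segment of admissible operators whose coefficients vary by at most $\varepsilon(z)$, in $C^2$ on the unit ball about $z$. The resolvent identity, (A1) and (A2) give
$$|\partial_s\log G_s(x,y)|\leqslant C\sum_p\int\varepsilon(z)G_s(p,z)e^{-\alpha d(p,z)}\,dz,\tag{2.4}$$
where $p$ runs over unit-spaced points of $[x,y]$.

We call a ray *$R$-good* if
$$G(x_t,x_s)\leqslant Re^{-(t-s)/R}\,G(x_s,x_t)\qquad(0\leqslant s\leqslant t),\tag{2.5}$$
and we then call its end a *good point*. A *net* is a family of subsets $Z_R(p)\subseteq\partial\mathbb H^2$ which increase with $R$ and become dense, uniformly in $p$, for the visual metric at $p$. Good rays are *abundant* if the ends of $R$-good rays from $p$ form a net.

**2.3 - Nested domains.** Fix a large constant $R_0$. Two domains $\Omega_1\subsetneq\Omega_0$ *agree on* a half-plane $U_0$ of $\Omega_0$ if $U_{-R_0}\subseteq\Omega_1$. The pair is *macroscopic* if, moreover, $x_0$ is at bounded distance from $\Omega_0\setminus\Omega_1$. Up to bounded changes of half-plane, which we make without comment, these notions do not depend on $h$.

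**Lemma & Definition 2.3.1**

*If $\Omega_1\subsetneq\Omega_0$ agree on $U_0$, then over $U_0$ the disk $D_{\Omega_1}$ is the normal graph of a positive function $f$, called the displacement. Furthermore,*

*(1) $f\asymp f(x_0)G_0(\cdot,x_0)$, where $f(x_0)\leqslant C$, and $f(x_0)\asymp1$ in the macroscopic case;*

*(2) $\log(f/G_0(\cdot,x_0))$ has oscillation $O(e^{-\alpha t})$ on $U_t$; and*

*(3) $|\log(G_1/G_0)|\leqslant CG_0(x_t,x_0)$ on $U_t\times U_t$.*

**Proof:** By Lemma 2.1.1 and compactness, $f$ is defined and small on $U_{-R_0/2}$, and $f(x_0)$ is bounded below in the macroscopic case. As a difference of two solutions, $f$ solves a linear elliptic equation, so its derivatives are $O(f)$. Hence $(L_0-q)f=0$ with $q=O(f)$, and $L_1-L_0=O(f)$. By (2.3), $f$ decays exponentially away from $x_0$.

Using a cut-off, extend $L_0-q$ and $L_1$ by $L_0$ to the whole disk, and join either of them to $L_0$ by a segment. By (2.4), $G_s\asymp G_0$, and (1) follows from (A3). We may now take $\varepsilon=CG_0(\cdot,x_0)$ in (2.4). By (A1) and (A2), the term indexed by $p$ is then $O(G_0(p,x_0))$. This proves the estimate in (3) for both extended operators, and (2) follows from (A3).

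Finally, the Green functions of $L_1$ and of its extension both differ from the Dirichlet Green function of their common half-plane by $O(G(x,x_0)G(x_0,y))$. On $U_t\times U_t$, this is a relative error of $O(G(x_t,x_0)G(x_0,x_t))$, which proves (3). $\square$

The response of the area to a source at $y$ is measured by
$$u_\Omega(y):=\int G(x,y)H(x)\,dx\in\,]0,\infty].\tag{2.6}$$
This function is bounded below, satisfies Harnack's inequality, and is lower semicontinuous over $\mathrm{PD}$. Where it is finite, $L^*u=-H$. It is periodic and bounded when $\Omega$ is quasi-Fuchsian. Whenever it is bounded, $u^{-1}L^*u$ is admissible, so that Lemma 2.2.1 applies to $L^*$.

For a nested pair with bounded $u_0$ and $u_1$, the difference $w:=u_1-u_0$ satisfies
$$L^*w=Qf+O(f^2+f|w|_{C^2}).\tag{2.7}$$
Here $Q$ is a second order operator with bounded coefficients. It is symmetric, since $-Q$ is the hessian at the critical point $f=0$ of the functional $\int(1-u_0(\det A-k))\,d\mathrm{Area}$. Since $L^*w=O(G(\cdot,x_0))$, the boundary value $\mathrm b^*_\zeta w$ exists at every good point $\zeta$ of the common half-plane.

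## 3 - Inverse problems at infinity.

**3.1 - Overview.** Throughout this section, $L$ is a conformal operator on a hyperbolic plane $D$. By (A3), we may define its *cross ratio*
$$[\zeta_1,\zeta_2;\eta_1,\eta_2]_L:=\frac{(P_{\eta_1}/P_{\eta_2})(\zeta_1)}{(P_{\eta_1}/P_{\eta_2})(\zeta_2)}.$$

**Theorem 3.1.1**

*Let $L'$ be a conformal operator on $D'$. An orientation-preserving quasisymmetry $\partial D\to\partial D'$ which preserves cross ratios extends to an isometry $\Theta$. Moreover, there is a function $\psi>0$ such that $P'_\zeta\circ\Theta$ is a multiple of $\psi P_\zeta$ for every $\zeta$.*

**Theorem 3.1.2**

*Suppose that $L^*$ is admissible after conjugation by a function bounded above and below, and that good rays are abundant. Let $Q$ be a symmetric second order operator whose coefficients are bounded with all derivatives. Suppose that, for every $R$-good ray $(x_t)$ with end $\eta$, there is a solution $w_\eta$ of $L^*w_\eta=QP_\eta$ such that*

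*(1) $|w_\eta|\leqslant C_RP_\eta(x_t)$ outside $U_t$, for all $t\geqslant0$; and*

*(2) $\mathrm b^*_\zeta w_\eta=0$ at every good point $\zeta\neq\eta$.*

*Then there is a differential operator $T$, with smooth bounded coefficients, such that $L^*Tf=Qf$ whenever $Lf=0$.*

Both theorems are proven in Section 3.4.

**3.2 - Unique continuation from infinity.**

**Lemma 3.2.1**

*A bounded solution of $Lf=0$ on a half-plane whose boundary values vanish along an arc vanishes identically.*

**Proof:** Suppose the contrary. We work in the upper half-plane, and may assume that $|f|\leqslant1$ on the half-disk of radius $10$, with vanishing boundary values along its diameter. Choose $\theta<1$ such that a solution equal to $1$ on the boundary of a hyperbolic ball of radius $1/2$ is at most $\theta$ at its centre. Call $x\in[-1,1]$ *$\delta$-flat* if, for some $\rho\leqslant\delta$, we have $|f|\leqslant\theta^{1/\sqrt\rho}$ on the half-disk of radius $\rho$ about $x$.

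We first show that the measure of the set of $\delta$-flat points tends to $0$ with $\delta$. The function $v:=f/P_\infty$ is non-constant, and $\bar\partial\partial v=a\,\partial v$ with $|a|\leqslant C/y$. Set
$$s(z):=\frac1\pi\int a(\xi)\Big(\frac1{z-\xi}-\frac1{z-\bar\xi}\Big)d^2\xi,$$
integrating over a slightly smaller half-disk. Then $|s|\leqslant C(1+|\log y|)$, and $g:=e^{-s}\partial v$ is holomorphic, non-zero and $O(y^{-C})$. Subharmonicity of $\log|g|$ gives
$$\int_{-2}^2\log^-|g(x+2^{-j}i)|\,dx\leqslant Cj.$$
A flat point with $\rho\asymp2^{-j}$ is the centre of an interval of length $\asymp2^{-j}$ on which the integrand exceeds $2^{j/2}/C$. Such points thus have measure $O(j2^{-j/2})$, which is summable.

Next, for every $\delta$, the nodal set contains an arc in $[-1,1]\times\,]0,\delta[$ of horizontal extent $1/4$. Otherwise we may argue as follows. Consider the nodal set below a low generic horizontal line, and its components meeting $\{|x|<1/2\}$. They are graphs, and by the maximum principle they contain no cycle and no path with both ends on $\mathbb R$. Each is therefore a tree with at most one end on $\mathbb R$, its other ends being among the finitely many zeros on the line. The nodal set thus accumulates on $[-1/2,1/2]$ only along finitely many rays. If all these rays converge, then $f$ has constant sign near some interval, contradicting (A3). If one of them does not, then it provides the required arcs after a translation and rescaling.

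Let $N$ be such an arc, lying over an interval $I$, and let $y(x)$ be the height of its lowest point above $x$. Let $I_j$ be the set of $x\in I$ such that $|f|\leqslant\theta^j$ on $\{x\}\times\,]0,y(x)]$. By the maximum principle, $I_j$ is an interval. By the choice of $\theta$,
$$[x-y(x),x+y(x)]\subseteq I_j\ \Longrightarrow\ x\in I_{j+1}.$$
In particular, the middle half of $I$ lies in $I_{j_0}$, where $j_0:=\lfloor1/(16\delta)\rfloor$.

Let $x$ lie in the middle third of $I$, let $\rho$ be its distance to $N$, and let $j\geqslant j_0$ be maximal such that $[x-2\rho,x+2\rho]\subseteq I_j$. The nearest point of $N$ projects into $I_{j+1}$, so $x$ is within $2\rho$ of an endpoint of $I_{j+1}$. If $\rho\geqslant j^{-2}$, then $x$ is $\delta$-flat. The remaining points have measure at most $\sum_{j\geqslant j_0}8j^{-2}$. For small $\delta$, this contradicts the first step. $\square$

Modulo $L$, every real differential operator has a unique *normal form* $\xi_0+\mathrm{Re}\sum_{j\geqslant1}\xi_j\partial^j$.

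**Corollary 3.2.2**

*For every point $y$, every $m$ and every arc $I$, the vectors $(P_\zeta,\partial P_\zeta,\dots,\partial^mP_\zeta)(y)$, for $\zeta\in I$, span $\mathbb R\times\mathbb C^m$.*

**Proof:** A linear relation is a distribution $\tau$ at $y$, in normal form, such that $G^*\tau$ has vanishing boundary values along $I$. By Lemma 3.2.1, $G^*\tau$ is supported at $y$. The principal symbol of $\tau$ is then divisible by that of $L$, and so $\tau=0$. $\square$

**3.3 - Propagation of smallness.**

**Lemma 3.3.1**

*For every net and every $\varepsilon>0$, there exists $R$ such that every bounded solution $v$ on $U_0$ satisfies*
$$\sup_{U_2}|v|\leqslant\varepsilon\sup_{U_0}|v|+R\sup\{|\mathrm b_\zeta v|:\zeta\in Z_R(x_0)\cap\partial_\infty U_1\}.\tag{3.1}$$
*If $L$ is as in Theorem 3.1.2 and $|L^*v|\leqslant\sigma G(\cdot,x_0)$, the same holds for $\mathrm b^*$ and the net of good points, with $R\sigma$ added on the right.*

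**Proof:** Otherwise, there is a sequence of operators and functions with $\sup_{U_0}|v|=1$ and $\sup_{U_2}|v|\geqslant\varepsilon$, for which $R\to\infty$ whilst $\sigma$ and the boundary values tend to $0$. By (2.3), these functions decay uniformly on $U_2$, so they subconverge to a non-zero solution. For each fixed $R$, the convergence in Lemma 2.2.1 is uniform along rays to $Z_R(x_0)$. The boundary values of the limit thus vanish on a dense subset of an arc. They are continuous by (A3), and this contradicts Lemma 3.2.1. $\square$

We now identify $D$ with the strip $\{0<y<\pi\}$, and normalize Martin kernels and boundary values at the nearest point of the middle line. A *weight* is a function $\varpi(x)>0$ whose logarithm has bounded first and second derivatives. Let $Z^n_R\subseteq\mathbb R$ be the union, over all points $p$ of height $30/n$, of the parts of $Z_R(p)$ within $30/n$ of $\mathrm{Re}(p)$.

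**Lemma 3.3.2**

*Let $F$ be either a solution $f$ of $Lf=0$ or, in the setting of Theorem 3.1.2, a pair $(f,w)$ with $Lf=0$ and $L^*w=Qf$. Given a net (that of good points in the second case), a weight $\varpi$ and $N>0$, there exist $R$ and $C$ such that, for large $n$, the inequalities*
$$|F|\leqslant\varpi(x)(\pi-y)^{-N},\qquad|\mathrm b_\zeta F|\leqslant e^{-\pi n}\varpi(\zeta)\quad(\zeta\in Z_R^n)$$
*imply that $|F|\leqslant Cn^C\varpi(x)e^{-n(\pi-y)}$ for $y\leqslant\pi-1/(2n)$.*

**Proof:** Set $r:=1/n$ and $M(s):=\sup_{y\leqslant s}|f|/\varpi$. For compactly supported $v$, integration by parts gives
$$\int e^{2\phi}|\bar\partial v|^2\geqslant\frac12\int e^{2\phi}|v|^2\Delta\phi$$
in the euclidean metric. For $x_*\in\mathbb R$, take
$$e^\phi:=e^{-ny}\Big(\frac r{\sin y}\Big)^{K}\frac r{\varpi(x)\,|z-x_*|},$$
so that $\Delta\phi\geqslant K/\sin^2y-C$. Apply the inequality to $v$ with the weight $e^\phi/\sin y$, and to $\partial v$ with the weight $e^\phi\sin y$. For large fixed $K$, the lower order terms of $L$ are absorbed, and
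$$\|e^\phi v\|\leqslant C\|e^\phi Lv\|$$
in hyperbolic $L^2$ norms.

Now take $v=\chi(y)f$, where $\chi$ cuts off between the distances $r$ and $2r$ from each side. The last factor of $e^\phi$ makes all integrals converge. Interior estimates on euclidean balls of radius $r/2$ yield
$$|f|\leqslant C(1+ny)^Ce^{ny}\varpi(x)\big(M(3r)+n^Ce^{-\pi n}\big).\tag{3.2}$$
In particular, $M(30r)\leqslant CM(3r)+Cn^Ce^{-\pi n}$. Changing the base point of a boundary value from height $30r$ to the middle line costs a factor of $n^C$. So (3.1) gives $M(3r)\leqslant C\varepsilon M(30r)+CRn^Ce^{-\pi n}$. For small $\varepsilon$, we obtain $M(3r)\leqslant Cn^Ce^{-\pi n}$, and (3.2) is the desired bound for $f$.

For $w$, we repeat the argument with $L^*$. By the bound just proven, the source $Qf$ only contributes further terms of size $Cn^Ce^{-\pi n}$. $\square$

**3.4 - Continuation of the Green function.** In the setting of Theorem 3.1.1, equality of cross ratios provides a positive function $\kappa$ and multiples $F_\eta$ of $P'_\eta$ such that
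$$\mathrm b_\zeta F_\eta=\kappa(\zeta)\,\mathrm b_\zeta P_\eta\qquad(\zeta\neq\eta).\tag{3.3}$$
We then use the net $Z_R(p):=\partial D$. In the setting of Theorem 3.1.2, (3.3) holds at good points with $D':=D$, $F_\eta:=(P_\eta,w_\eta)$ and $\kappa:=(1,0)$.

**Lemma 3.4.1**

*Let $o\in D$, and let $I$ be the ideal boundary of a half-plane whose bounding geodesic passes through $o$. On the half-plane of $D'$ over $I$, there is a solution $g$ of the equations satisfied by the $F_\eta$, locally bounded near $I$, with $\mathrm b_\zeta g=\kappa(\zeta)\mathrm b_\zeta G(\cdot,o)$. Near the bounding geodesic, $g$ grows at most like a fixed negative power of the distance to it.*

**Proof:** Use strip coordinates on $D$ and $D'$ in which $I=\mathbb R$ and $o=i\pi/2$. Let $\mu$ be a signed measure on $\mathbb R$ of mass at most $1$. Apply Lemma 3.3.2 to $\int P^*_\zeta\,d\mu(\zeta)$, with the two sides of the strip exchanged. The function $\varphi$ which makes $L^*$ admissible is accounted for by the weight $1/\varphi(x+i\pi/2)$. Since $\mathrm b^*_\eta P^*_\zeta=\mathrm b_\zeta P_\eta$ and $P^*_\zeta(o)=\mathrm b_\zeta G(\cdot,o)$, we obtain
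$$\Big|\int\mathrm b_\zeta G(\cdot,o)\,d\mu\Big|\leqslant Cn^C\Big(e^{-\pi n/2}+e^{\pi n/2}\sup_\eta\Big|\int\mathrm b_\zeta P_\eta\,d\mu\Big|\Big),$$
where $\eta$ runs over the analogue of $Z^n_R$ on the upper side. By the Hahn–Banach theorem in $C_0(\mathbb R)$, there is a finite combination $f_n=\sum a_iP_{\eta_i}$, over such points, with
$$\sum|a_i|\leqslant Cn^Ce^{\pi n/2},\qquad\sup_{\zeta\in\mathbb R}|\mathrm b_\zeta(f_n-G(\cdot,o))|\leqslant Cn^Ce^{-\pi n/2}.$$

With our normalizations, $\mathrm b_\zeta P_\eta$ is bounded, and it is comparable to $1$ when $\zeta$ and $\eta$ are roughly opposite. Quasisymmetries preserve the latter condition, so $|\kappa|$ is comparable to a weight $\varpi$. By (3.3), (A3), Harnack's inequality and hypothesis (1) of Theorem 3.1.2, we have $|F_{\eta_i}|\leqslant Cn^C\varpi(x)(\pi-y)^{-N}$.

Set $F^n:=\sum a_iF_{\eta_i}$. Lemma 3.3.2 gives
$$|F^{n+1}-F^n|\leqslant Cn^C\varpi(x)e^{n(y-\pi/2)}.$$
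Thus $F^n$ converges for $y<\pi/2$, and its limit has the stated properties. $\square$

By Lemma 3.2.1, the solutions obtained from different arcs agree where their half-planes overlap.

**Proof of Theorem 3.1.1:** The half-planes of Lemma 3.4.1 cover $D'$, unless all their bounding geodesics pass through one point $\Theta(o)$. If they covered $D'$, then $g$ would be a non-zero bounded global solution, which is absurd. The boundary map therefore conjugates half-turns to half-turns, and so extends to an isometry $\Theta$. We use it to identify $D'$ with $D$.

Since $g$ has polynomial growth at $o$, it equals $G'\tau_o$ for some distribution $\tau_o$ supported at $o$, of locally bounded order. Taking boundary values, we find that $P^*_\zeta=T(P'^*_\zeta/\kappa(\zeta))$ for a differential operator $T$ in normal form. Its coefficients are smooth by Corollary 3.2.2. By symmetry, $T$ has an inverse of the same kind on solutions. Orders of normal forms add under composition on a dense open set, so $T$ has order zero. Thus $L^*$ and $L'^*$ have proportional solutions. Taking adjoints, so do $L$ and $L'$. $\square$

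**Proof of Theorem 3.1.2:** Here $g=(G(\cdot,o),w)$ on $D\setminus\{o\}$. The function $w$ is bounded at infinity, and extends to a distribution with $L^*w=QG(\cdot,o)+\tau_o$. The distribution $\tau_o$ is supported at $o$, with order and coefficients bounded independently of $o$. At a good point $\zeta$, the equation $\mathrm b^*_\zeta w=0$ reads
$$\tau_o(P_\zeta)=-\int G(z,o)\,QP_\zeta(z)\,dz,$$
and the integral converges by (2.5). Let $T$ be the operator whose value at $o$ is the normal form of $\tau_o$. Then $TP_\zeta$ is smooth and $L^*TP_\zeta=QP_\zeta$. Good points are dense, and we conclude by Corollary 3.2.2. $\square$

## 4 - Combs.

**4.1 - Overview.** By the foliated Plateau theorem of Alvarez–Lowe–Smith (Theorem 2.1.3 of [4]), each vector of the unit sphere bundle $SX$ is normal to exactly one $k$-disk over a round domain. This defines a continuous section of the normal map $\nu:\mathrm{PD}\to SX$. Given a map $v$ defined on $\mathrm{PD}$, we denote by $\bar v$ its composition with this section.

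Fix $\nu_0\in SX$ and a Möbius coordinate in which its round domain is the unit disk. A *comb* of mesh $\varepsilon$ consists of:

(1) a quasidisk $\Omega_\bullet$ lying between the disks of radii $2$ and $2+\varepsilon$;

(2) a finite $\varepsilon$-dense set of angles $\theta_i$; and

(3) disjoint quasi-arcs $\sigma_i:[1/2,2]\to\overline{\Omega}_\bullet$, meeting $\partial\Omega_\bullet$ exactly at $\sigma_i(2)$, such that $\sigma_i[t,2]$ is within Hausdorff distance $\varepsilon$ of $[t,2]e^{i\theta_i}$ for all $t$.

For $t=(t_i)$ with $t_i\in[3/4,5/4]$, set $\Omega(t):=\Omega_\bullet\setminus\bigcup\sigma_i[t_i,2]$. Fix $\zeta_0\in\partial\Omega_\bullet$ away from the slits. Let $\tau_i$ be the boundary value at $\zeta_0$ of the displacement caused by removing $\sigma_i[t_i,2]$ alone from $\Omega_\bullet$. It is a continuous, strictly monotone function of $t_i$.

Suppose that the $i$-th slit is lengthened by a piece of small diameter $d$. The new tip is at distance at least $d/C$ from the old slit, since $\sigma_i$ is a quasi-arc, so this change is macroscopic. Moreover, $\Omega(t)$ and $\Omega_\bullet\setminus\sigma_i[t_i,2]$ agree near the tip. By Lemma 2.3.1, the displacement is thus locally comparable to the increment of $\tau_i$. It follows that $D_{\Omega(t)}$ is locally Lipschitz in $\tau$, and that its normal derivative $f_i$ with respect to $\tau_i$ is almost everywhere a positive multiple of the Martin kernel of the tip.

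A map $v$ from $\mathrm{PD}$ to a manifold is *of first order* along the comb if it is locally Lipschitz on this family of disks, and $dv$ vanishes on $\mathrm{Ker}(d\nu)$ at almost every point where $d\nu$ is onto.

**Theorem 4.1.1**

*Let $v$ be continuous, and of first order along combs of arbitrarily small mesh. On a neighbourhood $\mathcal O$ of $\nu_0$, the map $\bar v$ is a uniform limit of locally Lipschitz maps $\bar v_n$, each having the following property. There is an open set of pairs $(\nu,A)$ with $\det A=k$, projecting onto $\mathcal O$, each of which is the 2-jet of a $k$-disk along which $v=\bar v_n\circ\nu$ near the given point.*

In particular, taking $v$ constant, we see that the shape operators of the $k$-disks normal to a given vector cover an open subset of $\{\det A=k\}$.

**4.2 - Proof of Theorem 4.1.1.** Write nearby disks as graphs over a neighbourhood of the base point $y_0$ of $\nu_0$ in the round disk. Their normals are then their 1-jets. By Corollary 3.2.2, there are three points of the unit circle whose Martin kernels have independent 1-jets at $y_0$. Let $\chi_1,\chi_2,\chi_3\geqslant0$ be bump functions on short arcs about these points.

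Suppose that the mesh and $\max|t_i-1|$ are small. By Lemma 2.3.1(2), lengthening slits in one of these arcs moves the 1-jet, at points near $y_0$, within a narrow cone about the corresponding vector. Consequently, the 1-jet of the disk over $\Omega(t+s\cdot\chi)$ is an injective function of $s\in\mathbb R^3$ near $0$, where $s\cdot\chi$ is evaluated at the angles $\theta_i$. The same holds for the limiting domains $\{|z|<1+s\cdot\chi(\arg z)\}$.

By invariance of domain and stability of the degree, there exist a box $\mathcal B$ about $t=(1,\dots,1)$ and a neighbourhood $\mathcal O$ of $\nu_0$, of sizes independent of the comb, with the following property. For $t\in\mathcal B$ and $\nu\in\mathcal O$, there is a unique small $s=s(t,\nu)$ such that $\nu$ is normal to the disk over $\Omega(t+s\cdot\chi)$. This $s$ is continuous. The set
$$\mathcal F_\nu:=\{t+s(t,\nu)\cdot\chi:t\in\mathcal B\}$$
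is thus connected, and it contains every $t\in\mathcal B$ whose disk is normal to $\nu$. Upon shrinking $\mathcal O$, we may suppose that it always meets $\mathcal B$.

Choose one slit in each arc. By the cone property, the normal $\nu$ and the parameters $\tau_i$ of the other slits form local bi-Lipschitz coordinates on our family of marked disks. In these coordinates, $v$ depends only on $\nu$. It is therefore constant along $\mathcal F_\nu$, and this defines a locally Lipschitz map $\bar v_n$ on $\mathcal O$.

As the mesh tends to zero, domains $\Omega(t)$ approximate the round domains through points of $\mathcal O$, with corrections $s$ tending to zero. Hence $\bar v_n\to\bar v$ uniformly. Finally, by Corollary 3.2.2, five suitable slits move the 2-jet in independent directions, so the 2-jets attained over $\mathcal B$ form an open set. $\square$

## 5 - Interactions.

**5.1 - Overview.** Let $\Omega_\Gamma$ be a quasi-Fuchsian domain with stabilizer $\Gamma$. Let $\gamma\in\Gamma$ have attracting and repelling points $\gamma^\pm$, and parametrize its axis so that $\gamma x_t=x_{t+1}$. By (A2), there is a number $\lambda(\gamma)>0$ such that
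$$G(x_0,x_t)\asymp e^{-\lambda(\gamma)t}\qquad(t\geqslant0).$$
We call $\gamma$ *good* if $\lambda(\gamma)<\lambda(\gamma^{-1})$. Its axis is then a good ray.

**Lemma 5.1.1**

*If neither $h$ nor $h'$ has constant curvature, then every Jordan curve is approximated by quasi-Fuchsian curves each side of which has an element $\gamma$ with $\lambda(\gamma)<\lambda(\gamma^{-1})$ and $\lambda'(\gamma)\neq\lambda'(\gamma^{-1})$.*

Let $\Omega\subseteq\Omega_\Gamma$ contain a half-plane at the ideal point $\zeta$, and let $f$ be its displacement. Denote
$$m_\zeta(\Omega):=\mathrm b_\zeta f,\qquad m^*_\zeta(\Omega):=\mathrm b^*_\zeta(u_\Omega-u_{\Omega_\Gamma}).$$
The second number is defined when $\zeta$ is good and $u_\Omega$ is bounded. In Section 5.2, we construct a dense class of *decorated* domains, on each of which $u$ is bounded.

**Theorem 5.1.2**

*Let $\Omega_1$ and $\Omega_2$ be decorated domains containing half-planes at $\gamma^+$ and $\gamma^-$ respectively. There is a sequence $(I_n)$, each term of which is a limit of integer combinations of values of $\mathrm{MAS}_{k,h}$. The combinations do not depend on $h$, and are unchanged on replacing $(\gamma,\Omega_1,\Omega_2)$ by $(\gamma^{-1},\Omega_2,\Omega_1)$. If $\gamma$ is good, then*
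$$I_n=\big(m^*_{\gamma^+}(\Omega_1)\,m_{\gamma^-}(\Omega_2)+o(1)\big)\,G(x_0,x_n).\tag{5.1}$$

Theorem 5.1.2 is proven in Section 5.4, and Lemma 5.1.1 in Section 5.5.

**5.2 - Decorations.** We use the ping-pong principle behind the combination theorems of Gitik [15] and Baker–Cooper [7]. Consider convex sets $C_v\subseteq\mathbb H^3$ indexed by the vertices of a tree. Suppose that adjacent sets meet, and that distinct neighbours of any vertex are sufficiently far apart. Then a geodesic joining two of the sets passes, for each edge $vw$ between them, through a point uniformly close to both $C_v$ and $C_w$. In particular, the union is quasiconvex and non-adjacent sets are far apart.

Let $\Pi_0,\Pi_1\subseteq\Pi$ be quasiconvex subgroups whose limit sets meet. A finite index subgroup of $\Pi_i$ containing $\Pi_0\cap\Pi_1$ is *deep* if its other elements are all long. Arbitrarily deep subgroups exist by [1]. The principle applies to the unit neighbourhoods of convex hulls, since their coarse intersection is cocompact under $\Pi_0\cap\Pi_1$. Deep subgroups therefore generate a quasiconvex amalgam, whose limit set contains the union of the two limit sets and tends to it as the depth grows. This limit set is connected if the original two are.

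Recall also that the complementary components of a connected limit set of a quasiconvex subgroup are quasi-Fuchsian domains. Indeed, their stabilizers are closed surface groups by Ahlfors' finiteness theorem, and are convex cocompact.

A *decoration* of $\Omega_\Gamma$ consists of a quasi-Fuchsian domain $\Omega'\subsetneq\Omega_\Gamma$ whose boundary meets $\partial\Omega_\Gamma$, together with a deep subgroup $B$ of its stabilizer. The associated *decorated domains* are the components of the complement of the closure of
$$\Omega'\cup B\cdot(\hat{\mathbb C}\setminus\Omega_\Gamma).$$
Let $\Sigma_B$ be the quotient by $B$ of the disjoint union of their $k$-disks.

**Lemma 5.2.1**

*(1) Every annular neighbourhood of a Jordan curve contains an essential quasi-Fuchsian curve.*

*(2) Every domain $\Omega\subseteq\Omega_\Gamma$ containing $U_0$ is a limit of decorated domains containing $U_1$.*

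**Proof:** By Kahn–Marković [19] (see also [13]), any two disjoint round circles are separated by a quasi-Fuchsian curve. There is thus a closed chain of small, successively crossing, quasi-Fuchsian curves running around the annulus. Combine their groups one at a time, and take the boundary of a complementary component of the resulting limit set. This proves (1).

For (2), we may suppose that $\Omega$ is cut from $\Omega_\Gamma$ by a crosscut, with other side $V$. Complete the crosscut outside $\Omega_\Gamma$ to a Jordan curve, approximate this by a quasi-Fuchsian curve $c$, and combine the group of $c$ with $\Gamma$. One complementary component $\Omega'\subseteq\Omega_\Gamma$ of the limit set approximates $V$.

We claim that $\partial\Omega'$ meets $\partial\Omega_\Gamma$. Away from $\partial\Omega_\Gamma$, the limit set is a locally finite union of disjoint relatively closed pieces, one for each edge at the vertex of $\Gamma$. One piece is close to $c$ and the others are small. If the claim failed, $\partial\Omega'$ would lie in a single piece. This is absurd, since it is large and comes close to every point of $\partial V$. Finally, if $B$ is deep, the non-trivial translates of $\hat{\mathbb C}\setminus\Omega_\Gamma$ are small, and (2) follows. $\square$

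**5.3 - Renormalized area.** Let $B$ be a decoration, and let $\Gamma_j$ be finite index subgroups of $\Gamma$ decreasing to $\Gamma\cap B$. Let $C$ and $C'$ be the unit neighbourhoods of the convex hulls of $\hat{\mathbb C}\setminus\Omega_\Gamma$ and $\overline{\Omega'}$. The ping-pong principle applies to their translates by $\Pi_j:=\langle\Gamma_j,B\rangle$.

Consider the complementary components of the limit set of $\Pi_j$, other than the translates of $\Omega'$ and $\hat{\mathbb C}\setminus\overline\Omega_\Gamma$. Let $\Sigma_j$ be the quotient of their $k$-disks. This is a finite union of closed quasi-Fuchsian $k$-surfaces. Let $S_j:=D_{\Omega_\Gamma}/\Gamma_j$.

A $k$-disk stays within bounded distance of the convex hull of the boundary of its domain. So $\Sigma_j$ stays within bounded distance of the images of $\partial C$ and $\partial C'$. Fix a large $R$. Since distinct translates of $C'$ diverge from one another as $j\to\infty$, the part of $\Sigma_j$ within distance $R$ of $C'$ converges smoothly to a compact part of $\Sigma_B$. Seen from any other point of $\Sigma_j$, the omitted set is close to a single translate of $\hat{\mathbb C}\setminus\Omega_\Gamma$. The rest of $\Sigma_j$ is therefore the graph of a small function $f_j>0$, with $|Lf_j|\leqslant\varepsilon f_j$, over the complement of a fixed compact piece of $S_j$.

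Let $\varrho$ be a smoothing of the distance to this piece, and write $u_0:=u_{\Omega_\Gamma}$. For small $\alpha$, we have $L^*(u_0e^{\alpha\varrho})\leqslant-e^{\alpha\varrho}/C$. Green's formula then gives $\int f_je^{\alpha\varrho}\leqslant C$. Hence
$$\mathcal A(B):=\lim_{j\to\infty}\big(\mathrm{Area}(\Sigma_j)-\mathrm{Area}(S_j)\big)\tag{5.2}$$
exists. It is the difference between the areas of $\Sigma_B$ and $D_{\Omega_\Gamma}/(\Gamma\cap B)$, whose ends are compared as graphs of integrable functions.

On the ends of $\Sigma_B$, the function $u_0$ is a strict supersolution for $L^*$. Exhaust $\Sigma_B$ by Dirichlet problems. Green's formula with $u_0$ bounds (2.6) over the compact part, and the maximum principle then gives $u\leqslant Cu_0$ on the ends. Thus $u$ is bounded on $\Sigma_B$.

Now let $B_1$ and $B_2$ be the decorations of Theorem 5.1.2, and denote $B_2^n:=\gamma^nB_2\gamma^{-n}$. For large $n$, the same discussion applies to $B_1$ and $B_2^n$ together, with $\Gamma_j$ decreasing to the free product of $\Gamma\cap B_1$ and $\Gamma\cap B_2^n$. We define
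$$I_n:=\mathcal A(B_1*B_2^n)-\mathcal A(B_1)-\mathcal A(B_2).$$

**5.4 - Proof of Theorem 5.1.2.** Let $\Sigma_1,\Sigma_2,\Sigma_{12}$ be the surfaces of $B_1$, $B_2^n$ and $B_1*B_2^n$. For large fixed $R$, they contain the graphs of small functions $f_1,f_2,f_{12}$ over $U_R\setminus U_{n-R}$. By ping-pong, the part of $\Sigma_{12}$ to the left of $x_{n-R}$ is the graph of a small function $\phi\geqslant0$ over the corresponding part of $\Sigma_1$. The symmetric statement holds on the right.

Write $\lambda:=\lambda(\gamma)$ and $\mu:=\lambda(\gamma^{-1})$, fix a small $\varepsilon$, and set
$$a_i:=e^{-(\mu-\varepsilon)i},\qquad a'_i:=e^{-(\lambda-\varepsilon)(n-i)}.$$
We claim that, on $U_i\setminus U_{i+1}$,
$$f_1,\ f_{12}-f_2=O(a_i),\qquad f_2,\ f_{12}-f_1=O(a_i').\tag{5.3}$$
Consider $f_{12}-f_1$, for example. It is a positive solution of an equation close to $L$. By (2.4) and the representation used in Lemma 2.2.1, it is $O(a'_i+Ma_i)$, where $M$ is its supremum at the left end. By the maximum principle for $\phi$ on $\Sigma_1$, we also have $M\leqslant C(a'_i+Ma_i)$ for every $i$. Taking $i$ large but fixed gives $M=O(a'_0)$, which proves (5.3).

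Set $e:=f_{12}-f_1-f_2$. The non-linearity of the equation is quadratic, so (5.3) gives $Le=O(a_ia'_i)$. The same bound holds for $e$ itself at the two ends. Summing against the Green function, we obtain $e=O(a_ia_i')$ throughout.

Now choose $j$ such that $a_j\asymp a_j'$, and cut all four surfaces over $\partial U_j$. Since $\lambda<\mu$, we have $n^2a_ja'_j=o(e^{-\lambda n})$ for small $\varepsilon$. Along the cut, the displacements are also $O(e^{-\alpha d(\cdot,x_j)})$, so integration over it costs at most a factor of $n$. Let $\omega(v,f)$ be the term on the cut in Green's formula for the integral of $vLf-fL^*v$ over the left side.

The areas of the left parts of $\Sigma_{12}$ and $\Sigma_1$ differ by $\int H\phi=-\int\phi L^*u_1$, up to quadratic errors. Since $L\phi=O(\phi^2)$, Green's formula bounds $\int\phi$ by its boundary term. The difference of areas is thus $\omega(u_1,f_2)+o(e^{-\lambda n})$. Treating the other three differences likewise, we obtain
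$$I_n=\omega(u_1-u_0,f_2)-\omega(u_2-u_0,f_1)+o(e^{-\lambda n}).$$

By (2.3) and (2.7), applied along the reversed axis, $u_2-u_0=O(a_j')$ on the cut. The second term is therefore negligible. By Lemma 2.2.1, $u_1-u_0$ is $O(e^{-\lambda j})$ on the cut, and it is asymptotic to $m^*_{\gamma^+}(\Omega_1)G(x_0,\cdot)$ at bounded distance from $x_j$. By Lemma 2.3.1, $f_2$ is uniformly asymptotic to $m_{\gamma^-}(\Omega_2)G(\cdot,x_n)$ on the cut. Since $\omega(G(x_0,\cdot),G(\cdot,x_n))=G(x_0,x_n)$, dominated convergence yields (5.1). $\square$

**5.5 - Proof of Lemma 5.1.1.** We first show that $d\beta\not\equiv0$ on some $k$-disk. In an orthonormal frame, (2.2) gives
$$k\,d\beta(e_1,e_2)=(\nabla_{e_1}\mathrm{Ric})(\nu,Ae_2)-(\nabla_{e_2}\mathrm{Ric})(\nu,Ae_1)+\mathrm{Ric}(\nu,R(e_1,e_2)\nu).$$
This is affine in $A$. If it vanished on all disks, then by the remark following Theorem 4.1.1 it would vanish for every symmetric $A$. Hence $\nabla\mathrm{Ric}$ would vanish on orthonormal triples, so that its symmetrization would be pure trace. The trace-free Ricci tensor would then be a conformal Killing tensor. Such tensors vanish on closed negatively curved manifolds [14], so $h$ would have constant curvature.

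The condition $d\beta\not\equiv0$ is open, so it holds for some Jordan domain. Attach tiny $\Pi$-translates of this domain to both sides of a given curve by very thin channels, and do the same for $h'$. By Lemma 5.2.1, we obtain approximating quasi-Fuchsian curves with $d\beta\not\equiv0$ and $d\beta'\not\equiv0$ on both sides.

On either side, $e^{\lambda(\gamma)}=P_{\gamma^+}(\gamma o)/P_{\gamma^+}(o)$. For $a,b\in\Gamma$ with distinct axes, (A3) therefore gives
$$\lambda(a^nb^n)-n\lambda(a)-n\lambda(b)\longrightarrow\log[a^-,b^-;a^+,b^+]_L.\tag{5.4}$$
The exponent of $\gamma$ for $L^*$ is $\lambda(\gamma^{-1})$. If $\lambda(\gamma)=\lambda(\gamma^{-1})$ for all $\gamma$, then $L$ and $L^*$ have the same cross ratios. Theorem 3.1.1 then shows that $\beta$ is exact, which is absurd.

There is thus an asymmetric element $a$ for $h$, and likewise one, $b$, for $h'$. If neither is asymmetric for both metrics, then $a^nb^n$ is, for large $n$, by (5.4). It remains only to replace this element by its inverse if necessary. $\square$

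## 6 - Non-vanishing.

**6.1 - Overview.** Throughout this section, $h$ has non-constant curvature and $\gamma\in\Gamma$ is good.

**Theorem 6.1.1**

*There is a decorated domain $\Omega$ with $m^*_{\gamma^+}(\Omega)\neq0$.*

We argue by contradiction. We show that $u$ would otherwise descend to a function on $SX/\Pi$ solving an overdetermined system, which has solutions only in constant curvature.

**6.2 - Implants.**

**Lemma 6.2.1**

*Let $V$ be a half-plane of $\Omega_\Gamma$. For every half-plane $U$ of every domain $\Omega$, there exist $g\in\Pi$ and $Y\subseteq U$ such that $\Omega\setminus Y$ is a domain, $gV\subseteq\Omega\setminus Y\subseteq g\Omega_\Gamma$, and the bases of $U$ and $gV$ are at uniformly bounded distance in $\Omega\setminus Y$.*

**Proof:** Choose $g$ sending the closure of $V\cup(\hat{\mathbb C}\setminus\Omega_\Gamma)$ into a round disk in $U$. Join the two bases by a corridor. Let $Y$ be the union of $g(\hat{\mathbb C}\setminus\Omega_\Gamma)$ with an arc in $U$ which runs from it to $\partial\Omega$, avoiding $gV$ and the corridor. By compactness of $\mathrm{PD}/\Pi$, finitely many choices of $g$ and of corridor suffice modulo $\Pi$. $\square$

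**Lemma 6.2.2**

*If $m^*_{\gamma^+}$ is bounded above over decorated domains which agree with $\Omega_\Gamma$ on $U_0$, then $u$ is bounded and continuous over $\mathrm{PD}$.*

**Proof:** For such a domain, $w:=u_\Omega-u_0$ satisfies $L^*_\Omega w=O(G(\cdot,x_0))$ on $U_0$, with uniform constants. Let $w_0$ be the bounded solution of the same equation which equals $-u_0$ on $\partial U_0$. Both $w_0$ and its boundary value are uniformly bounded. The function $w-w_0$ is a bounded positive solution of the homogeneous equation. By (A3), its value at $x_1$ is comparable to its boundary value. Hence $u_\Omega(x_1)\leqslant C$.

By Lemma 5.2.1 and lower semicontinuity, this bound holds for all subdomains of $\Omega_\Gamma$ containing a slightly larger half-plane $V$. Now let $(\Omega,y)$ be arbitrary, and apply Lemma 6.2.1 to a half-plane $U$ at large fixed distance from $y$. By Harnack's inequality, $u_{\Omega\setminus Y}(y)\leqslant C$. By Lemma 2.3.1(3), this bounds the part of the integral (2.6) for $\Omega$ which lies outside an enlargement of $U$. Two opposite choices of $U$ bound the whole integral. Continuity follows, since $u$ is now the unique bounded solution of $L^*u=-H$. $\square$

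For the rest of this section, we suppose that Theorem 6.1.1 is false. Then $u$ is bounded and continuous. By Lemma 5.2.1 and the uniform rate in Lemma 2.2.1, $m^*_{\gamma^+}$ vanishes on all subdomains of $\Omega_\Gamma$ which contain a half-plane at $\gamma^+$.

**Lemma 6.2.3**

*If any two nested domains agree near a good point $\zeta$, then $\mathrm b^*_\zeta(u_1-u_0)=0$.*

**Proof:** Let $(x_t)$ be a ray to $\zeta$. Remove from both domains the set $Y\subseteq U_s$ given by Lemma 6.2.1 for a half-plane $V$ at $\gamma^+$. Let $w_s$ be the difference of the new functions $u$. By Lemma 2.3.1(3), the ray from $x_0$ to $g\gamma^+$ is good, uniformly in $s$. The boundary value of $w_s$ at $g\gamma^+$ vanishes by the preceding remark. Lemma 2.2.1 thus gives $|w_s(x_t)|\leqslant Ce^{-\alpha t}G(x_0,x_t)$ for $t\leqslant s-C$. Let $s$, and then $t$, tend to infinity. $\square$

**6.3 - The function $u$ is of first order.** By Lemma 5.1.1, there are combs of arbitrarily small mesh in which $\partial\Omega_\bullet$ and all the slits lie on quasi-Fuchsian curves having good elements on both sides. Fix such a comb.

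**Lemma 6.3.1**

*Good rays are abundant in $\Omega(t)$, uniformly in $t$.*

**Proof:** By cocompactness, they are abundant in each of the finitely many quasi-Fuchsian domains involved. By Lemma 2.3.1(3), it suffices to find, at bounded distance from any point $p$, a half-plane on which some subdomain $V$ agrees both with $\Omega(t)$ and with one of these domains. We use standard estimates for conformal maps [25].

Let $d$ be the euclidean distance from $p$ to $\partial\Omega(t)$. By Beurling's estimate, half of the harmonic measure from $p$ is carried by points within $Cd$ of $p$ and at least $d/C$ from the ends of all slits. Fix a small $\delta$, and cover this set by boundedly many arcs of diameter $\delta d$. One side $I$ of one of these arcs has harmonic measure bounded below.

The Poincaré half-plane $V$ over $I$ is then at bounded distance from $p$. By the Gehring–Hayman theorem, it has diameter $O(\delta d)$. It thus misses the whole quasicircle carrying $I$, and so lies in one of its sides. The boundary of $V$ in this side is a crosscut, which has small harmonic measure from a point at large bounded depth in $V$. By Beurling's projection theorem, $V$ agrees with both domains beyond this point. $\square$

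**Lemma 6.3.2**

*On each $D_{\Omega(t)}$, there is an operator $T$ of order at most $1$, with bounded coefficients, such that $L^*Tf=Qf$ whenever $Lf=0$.*

**Proof:** Given an $R$-good ray with end $\eta$, remove the closure of $U_s$ from $\Omega(t)$. Let $f$ and $w$ be the resulting displacement and change of $u$. By (2.3) along the reversed ray, together with (2.5), we have $|w|\leqslant C_RG(x_r,x_s)$ outside $U_r$, for $r\leqslant s-C$. As $s\to\infty$, the pair $(f,w)/f(x_0)$ therefore subconverges to a pair $(P_\eta,w_\eta)$. By (2.7) and Lemma 6.2.3, this pair satisfies the hypotheses of Theorem 3.1.2, which provides $T$.

Suppose that the leading term of $T$ is $\mathrm{Re}(\xi\partial^m)$, with $m\geqslant2$. The coefficient of $\partial^{m+1}$ in the normal form of $L^*T-Q$ gives $\bar\partial\xi=\beta^{0,1}\xi$. With respect to the metric $\mathrm{II}$, of curvature $K_{\rm II}$, it follows that
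$$\Delta\log|\xi|\geqslant-mK_{\rm II}+\mathrm{div}\beta.$$
Near $\zeta_0$, the right-hand side is asymptotic to its counterpart on the closed surface covered by $\Omega_\bullet$, which has positive mean. After subtracting a bounded function from $\log|\xi|$, we obtain a function which is bounded above, with uniformly positive laplacian on a half-plane. The Green potential of the area of a half-plane diverges, so this function is identically $-\infty$. By unique continuation, $\xi=0$, which is absurd. $\square$

**Lemma 6.3.3**

*The function $u$ is of first order along the comb.*

**Proof:** Lengthen one slit slightly, and let $(x_r)$ be a ray leaving the modification. By Lemmas 3.3.1 and 6.2.3, the change $w$ of $u$ satisfies
$$\sup_{U_{r+2}}|w|\leqslant\varepsilon\sup_{U_r}|w|+C_\varepsilon f(x_r).$$
Since $f(x_0)\asymp1$ and $f(x_r)\leqslant Cf(x_{r+2})$, iteration with small $\varepsilon$ gives $\sup_{U_r}|w|\leqslant Cf(x_r)$. Thus $u$ is locally Lipschitz in $\tau$.

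Its derivative $w_i$ along the normal variation $f_i$ solves $L^*w_i=Qf_i$. Away from the tip, it is bounded and has vanishing boundary values at good points. The same is true of $Tf_i$, by (2.5). Lemma 3.2.1 gives $w_i=Tf_i$. As $T$ has order at most $1$, the result follows. $\square$

**6.4 - Proof of Theorem 6.1.1.** On $SX/\Pi$, let $\theta$ be the contact form and $\mathcal X$ the geodesic vector field. Let $\nabla^h$ and $\nabla^v$ be the horizontal and vertical gradients, with values in $\nu^\perp$. Let $\Phi$ and $\Psi$ be the natural 2-forms which restrict on Gauss lifts to $d\mathrm{Area}$ and $(\det A-k)\,d\mathrm{Area}$ respectively.

For a smooth function $a$, the first variation of $\int(\Phi-a\Psi)$ along an arbitrary surface has density
$$E=(k-\det A)\mathcal Xa+(1+ka)H-a\langle\hat A,W\rangle+\mathrm{div}\big(k\nabla^va+\hat A\nabla^ha-a\,\mathrm{Ric}(\nu)^\top\big).$$
On $k$-surfaces, this equals $L^*a+H$. Expanding the surface divergence gives $E=e_2\det A+\langle e_1,A\rangle+e_0$, where the $e_i$ are affine differential expressions in $a$, with
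$$e_2=\mathrm{div}^v\nabla^ha-\mathcal Xa,\qquad\mathrm{Tr}(e_1)=\mathrm{div}^h\nabla^ha+k\,\mathrm{div}^v\nabla^va+\text{lower order terms}.\tag{6.1}$$

Let $\bar u_n$ be given by Theorem 4.1.1. For every smooth local field $A(\nu)$ in the corresponding open set, $\bar u_n$ is a viscosity solution of $ke_2+\langle e_1,A\rangle+e_0=0$. Indeed, it solves this equation classically along a disk with the given 2-jet through each point. For linear degenerate elliptic equations with smooth coefficients, viscosity solutions are distributional solutions [17]. Varying $A$ and passing to the limit, we see that $a:=\bar u$ satisfies
$$e_1=0,\qquad e_0+ke_2=0.$$
By (6.1) and Hörmander's theorem [16], $a$ is smooth. Thus $E=e_2(\det A-k)$.

We now use the Poincaré–Cartan form (see [8]). There is a 1-form $\eta$ such that $d(\Phi-a\Psi+\theta\wedge\eta)=\theta\wedge\Xi$, where $\Xi$ is primitive and restricts to $E\,d\mathrm{Area}$ on Gauss lifts. Hence $e_2\,\theta\wedge\Psi$ is closed. Since $\Psi$ is non-degenerate on contact planes, $|de_2|\leqslant C|e_2|$ along legendrian curves. Any two points are joined by such a curve, so $e_2$ vanishes either everywhere or nowhere. By (6.1) it has mean zero, and so
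$$\mathrm{div}^v\nabla^ha=\mathcal Xa.\tag{6.2}$$

Pestov's identity [24] reads
$$\|\nabla^v\mathcal Xa\|^2-\|\mathcal X\nabla^va\|^2=2\|\mathcal Xa\|^2+\langle W\nabla^va,\nabla^va\rangle.$$
Substituting $\mathcal X\nabla^va=\nabla^v\mathcal Xa-\nabla^ha$ and using (6.2), we obtain
$$4\|\mathcal Xa\|^2+\|\nabla^ha\|^2+\langle W\nabla^va,\nabla^va\rangle=0.$$
Thus $a$ is a positive constant, and $E=0$.

Let $\sigma(\nu)$ be the sectional curvature of $\nu^\perp$. By the Gauss–Bonnet theorem, the integral of $1+ka+a\sigma$ over a convex sphere is invariant under deformation, and hence zero. Flattening small spheres onto disks shows that this even function vanishes. So $h$ has constant curvature, which is absurd. $\square$

## 7 - Rigidity.

**7.1 - Matching displacements.**

**Proof of Theorem 1.1.2:** In constant curvature, the areas are multiples of a fixed number by the Gauss–Bonnet theorem. Otherwise, by Lemma 5.1.1 and Theorems 5.1.2 and 6.1.1, the closure of the group that they generate contains non-zero numbers $I_n$ tending to $0$. $\square$

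Suppose now that $\mathrm{MAS}_{k,h}=\mathrm{MAS}_{k,h'}$. If one metric has constant curvature, then so does the other by Theorem 1.1.2. The constants agree by the Gauss–Bonnet theorem, and we conclude by Mostow's theorem. We henceforth suppose that neither has constant curvature, and we choose $\Omega_\Gamma$ and $\gamma$ as in Lemma 5.1.1.

Applying Theorems 5.1.2 and 6.1.1 to both metrics leaves two possibilities. In each, $\kappa$ is a non-zero constant, and the identity holds on decorated domains.

(a) $\gamma$ is good for $h'$, and $m_{\gamma^-}=\kappa m'_{\gamma^-}$.

(b) $\gamma^{-1}$ is good for $h'$, $\lambda(\gamma)=\lambda'(\gamma^{-1})$, and $m^*_{\gamma^+}=\kappa m'_{\gamma^+}$.

**Lemma 7.1.1**

*Case (b) does not occur.*

**Proof:** Suppose that it does. By Lemma 6.2.2, $u$ is bounded and continuous. By density and equivariance, $m^*_\zeta$ is then a non-zero multiple of $m'_\zeta$, on all subdomains, for every $\zeta\in\Gamma\gamma^+$.

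Let $\Omega\subseteq\Omega_\Gamma$ contain half-planes at distinct points $\zeta_1,\zeta_2\in\Gamma\gamma^+$ and $\eta_1,\eta_2\in\Gamma\gamma^-$. Remove from it a half-plane lying $s$ periods along the ray to $\eta_i$, and rescale by $e^{\lambda(\gamma)s}$. As $s\to\infty$, the displacement for $h$ tends to zero, and that for $h'$ subconverges to a non-zero multiple of $P'_{\eta_i}$. By (2.3), (2.7) and (A4), the change of $u$ subconverges to a multiple of $P^*_{\eta_i}$. Comparing boundary values at $\zeta_1$ and $\zeta_2$ gives
$$\rho(\Omega):=\log[\zeta_1,\zeta_2;\eta_1,\eta_2]_{L^*}=\log[\zeta_1,\zeta_2;\eta_1,\eta_2]_{L'}.\tag{7.1}$$

Take $\zeta_i$ close to $\eta_i$, and cut $\Omega_\Gamma$ along a crosscut which leaves only a narrow neck between the two pairs. By (A1) and (A2), this yields a domain $\Omega_1$ with $\rho(\Omega_1)\neq\rho(\Omega_\Gamma)$. We will show that this is absurd. Fix $o\in\Omega_1$.

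A *step* is a pair of domains between $\Omega_1$ and $\Omega_\Gamma$, the smaller of which is cut from the larger by a crosscut with distinct ends. Let $\delta\rho$, $\delta m$ and $\delta m'$ denote the corresponding increments of $\rho$, $m_{\zeta_1}$ and $m'_{\zeta_1}$. A step is *elementary* if it removes a half-plane whose nearest point $p$ is far from $o$. For elementary steps, Lemma 2.3.1 gives $\delta m\asymp G(o,p)$ and $\delta m'\asymp G'(o,p)$. Applying Lemma 2.3.1(3) to both expressions in (7.1), we obtain
$$|\delta\rho|\leqslant C_*\sqrt{\delta m\,\delta m'}.\tag{7.2}$$
Let $C_*$ be the best constant.

Any domain strictly between the two domains of a step contains a sub-arc of the crosscut, beyond which a small half-plane can be removed. Remove such half-planes by transfinite induction, taking Carathéodory limits at limit ordinals. Since $m_{\zeta_1}$ increases strictly, the process ends at a countable ordinal. All three functions are continuous, so the Cauchy–Schwarz inequality shows that (7.2) holds for every step.

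Now divide an elementary step into three. First, cut along a crosscut which follows $g\partial\Omega_\Gamma$ near $g\gamma^+$, for some $g\in\Pi$, so that the new domain shares a half-plane with $g\Omega_\Gamma$. As in Lemma 6.2.1, we may take its base at bounded distance from $p$. Next, remove the half-plane $gU_s$. Finally, remove what remains. The middle step accounts for proportions $\asymp e^{-\lambda(\gamma)s}$ of $\delta m$ and $\asymp e^{-\lambda'(\gamma)s}$ of $\delta m'$. Since $\lambda'(\gamma)>\lambda(\gamma)$, these differ by a definite amount for a large fixed $s$. The three steps thus satisfy
$$\sum\sqrt{\delta m_i\,\delta m_i'}\leqslant(1-\varepsilon)\sqrt{\delta m\,\delta m'},$$
with $\varepsilon>0$ uniform. Hence $C_*=0$, and $\rho(\Omega_1)=\rho(\Omega_\Gamma)$, which is absurd. $\square$

**Lemma 7.1.2**

*Let $\Omega_1,\Omega_2$ be proper subdomains of an arbitrary domain $\Omega$ which agree with it near an ideal point $\zeta$. Their displacements satisfy*
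$$(f_1/f_2)(\zeta)=(f'_1/f'_2)(\zeta).\tag{7.3}$$

**Proof:** By density and continuity, the identity in (a) holds for all subdomains of $\Omega_\Gamma$ containing a half-plane at $\gamma^-$. Let $(x_t)$ be a ray to $\zeta$. Remove from all three domains the set $Y\subseteq U_s$ given by Lemma 6.2.1 for such a half-plane. Then (7.3) holds for the new domains at $g\gamma^-$. By Lemma 2.3.1(2), it holds at $x_t$ up to a factor of $1+O(e^{-\alpha t})$. Let $s$, and then $t$, tend to infinity. $\square$

**7.2 - The contact transformation.** In (7.3), let $\Omega_1$ and $\Omega_2$ be obtained by removing half-planes which shrink to ideal points. We see that $L$ and $L'$ have the same cross ratios, for every domain $\Omega$. Theorem 3.1.1 thus provides a conformal map $\Theta:D_\Omega\to D'_\Omega$ fixing every prime end. These maps move points of $\Omega$ by uniformly bounded distances, and are characterized by this property. They are therefore equivariant and continuous over $\mathrm{PD}$.

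Let $v:\mathrm{PD}\to SX'$ be the $h'$-unit normal at the image point, where $SX'$ is the unit sphere bundle of $h'$. The foliated Plateau theorem for both metrics shows that $\bar v:SX\to SX'$ is an equivariant homeomorphism.

**Lemma 7.2.1**

*The map $v$ is of first order along every comb.*

**Proof:** By (7.3), the boundary values at $\zeta_0$ of displacements from $\Omega_\bullet$ are proportional for the two metrics. Normalize them to be equal. In particular, the parameters $\tau$ are the same for both. Normalize the Martin kernels of $\Omega(t)$ to have boundary value $1$ at $\zeta_0$, measured against the Green function of $\Omega_\bullet$. Then
$$P'_\eta\circ\Theta=\psi P_\eta\qquad\text{and}\qquad f'_i\circ\Theta=\psi f_i,\tag{7.4}$$
with the same $\psi$ for all $\eta\neq\zeta_0$ and all $i$.

For $\eta\in\partial\Omega_\bullet$ away from the slits, Lemma 2.3.1(3) shows that $P_\eta$ and $P'_\eta$ are locally Lipschitz in $\tau$. Near any given point, choose three of these kernels with independent 1-jets. The implicit function theorem then shows that $\Theta$, $\Theta^{-1}$ and $\psi$ are locally Lipschitz.

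By (7.4), $v^*\theta'=\psi\,\nu^*\theta$. Lipschitz pull-back commutes with $d$, and so, almost everywhere,
$$v^*d\theta'=d\psi\wedge\nu^*\theta+\psi\,\nu^*d\theta.$$
Where $d\nu$ is onto, so is $dv$, by (7.4). At such a point, $dv$ sends each vector of $\mathrm{Ker}(d\nu)$ to a contact vector which is $d\theta'$-orthogonal to the whole contact plane, and which therefore vanishes. $\square$

Following Labourie [20], furnish the contact planes $\nu^\perp\oplus\nu^\perp$ with the complex structure
$$J(a,b):=(k^{-1/2}\nu\times b,\ k^{1/2}\nu\times a).$$
Gauss lifts of $k$-surfaces are $J$-holomorphic, with the conformal structure of $\mathrm{II}$. The unit normal bundle of a geodesic, called its *tube*, is also $J$-holomorphic. It has the conformal coordinate $\sqrt k\,s+i\vartheta$, where $s$ is arc length and $\vartheta$ is the angle in a parallel frame.

**Lemma 7.2.2**

*The restriction of $\bar v$ to every tube is legendrian and $J$-holomorphic.*

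**Proof:** Let $\bar v_n$ be given by Theorem 4.1.1. At each point of differentiability, $d\bar v_n$ sends an open set of complex lines complex-linearly into the contact plane. It thus does the same for the whole contact plane. By Fubini's theorem, $\bar v_n$ is holomorphic along almost every tube. Extend $J$ to $SX'\times\mathbb R$. Lipschitz holomorphic curves are smooth, and uniform limits of holomorphic curves are holomorphic (see [22]). The result follows. $\square$

**7.3 - Proof of Theorem 1.1.1.** Let $\ell$ and $\ell'$ be the axes, for $h$ and $h'$, of some $g\in\Pi$. Let $(x,\nu)$ be the restriction of $\bar v$ to the tube of $\ell$. In conformal coordinates, holomorphy reads
$$\sqrt k\,x_1=-\nu\times\nabla_2\nu,\qquad\sqrt k\,x_2=\nu\times\nabla_1\nu,$$
where $x_i:=\partial_ix$. Hence
$$\nabla_1x_1+\nabla_2x_2=-2\sqrt k\,x_1\times x_2-k^{-1/2}\,\nu\times R(x_1,x_2)\nu.$$
The last term is orthogonal to $\nu$ and is $O(|x_1\times x_2|)$, so it is a bounded combination of $x_1$ and $x_2$.

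Let $r$ be the distance from $x$ to $\ell'$. By Riccati comparison, the level sets of the distance to $\ell'$ are strictly convex with extrinsic curvature greater than $k$. Let $dx^\top$ be the component of $dx$ tangent to these level sets. Locally on $\{r>0\}$, we obtain
$$\Delta r\geqslant C^{-1}|dx^\top|^2-C|dr|.$$
By equivariance, $r$ attains its maximum. If this were positive, then $r$ would be constant by the strong maximum principle. Then $dx$, and hence $\nabla\nu$, would vanish, contradicting injectivity. So $x$ lies in $\ell'$. As $dx$ is non-zero on a dense set and orthogonal to $\nu$, the image lies in the tube of $\ell'$.

Thus $\bar v$ restricts to a conformal equivalence between two flat cylinders of circumference $2\pi$. It therefore preserves distances between base points. Closed geodesics are dense, so by continuity this holds for every pair of vectors normal to a common geodesic.

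Any two vectors at the same point form such a pair, so $\bar v$ covers an equivariant map $X\to X$. Any two points lie on a geodesic, so this map is an isometry from $h$ to $h'$. Being equivariant, it descends to an isometry homotopic to the identity. $\square$

**7.4 - Proof of Theorem 1.1.3.** The first variation of $\int H$ has density $2\det A-\mathrm{Ric}(\nu,\nu)$, which is positive on $k$-surfaces. Use this density in place of $H$ in (2.6), and replace $\Phi$ by the 2-form which restricts to $H\,d\mathrm{Area}$. In Section 5.4, the first variation acquires a term on the cut which is linear in the displacement, and which cancels from the mixed difference up to the same quadratic errors.

The only other change is in Section 6.4, where now $e_2=2+\mathrm{div}^v\nabla^ha-\mathcal Xa$. This has non-zero mean, and so vanishes nowhere. The linearization of the Euler–Lagrange expression $e_2(\det A-k)$ is symmetric, so $e_2L$ is symmetric on every $k$-disk. Thus $\beta$ is exact on every $k$-disk, which contradicts Section 5.5.

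Theorem 6.1.1 therefore holds for energy. Since neither metric has constant curvature, the argument from the alternative (a), (b) onwards applies unchanged. $\square$

## A - Notation.

| Symbol | Description |
| --- | --- |
| $\mathrm{PD}$, $D_\Omega$ | Pointed domains, and the $k$-disk facing $\Omega$ |
| $L$, $G$, $P_\zeta$ | Jacobi operator, Green function and Martin kernel |
| $U_t$, $\mathrm b_\zeta$ | Half-plane based at $x_t$, and boundary value at $\zeta$ |
| $f$, $u$ | Displacement, and response of the area |
| $m_\zeta$, $m^*_\zeta$ | Boundary values of the displacement and of the change of $u$ |
| $\mathcal A(B)$, $I_n$ | Renormalized area and its mixed difference |
| $\bar v$ | Restriction of $v$ to round domains, viewed on $SX$ |
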